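\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dd}{\partial}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\pin}{\psi_{\mathrm{in}}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}

\begin{document}

\title{Isolated singularities of timelike maximal hypersurfaces in Minkowski space}
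\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for every $d\geq2$ there is an entire timelike graph of vanishing mean curvature in $\RR^{1+(d+1)}$ which has exactly one singular point. The graph is $C^1$, its slope is arbitrarily small, and it is $C^\infty$ away from this point, near which the scalar curvature is unbounded. Thus a relativistic membrane evolving from smooth, compactly supported data can become singular at one instant and be smooth at every later time. In particular the singularity does not propagate, not even along its future light cone. The proof constructs a sequence of waves accumulating at the singular point, each of which regularizes the next by an exponential red-shift.
\end{abstract}

\tableofcontents

\section{Introduction \& statement of main results}

A $C^1$ minimal hypersurface in Euclidean space is analytic. For timelike maximal hypersurfaces in Minkowski space the equation is hyperbolic, and one expects a different rule: singularities may form, and once formed they travel along null geodesics. In this article we show that a singularity may instead appear at a single point of spacetime and disappear at once.

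We work with graphs $z=\phi(t,x)$ over $\RR^{1+d}$. Writing $\la\cdot,\cdot\ra$ for the Minkowski product, the graph is timelike when $1+\la d\phi,d\phi\ra>0$, and its mean curvature vanishes when
\begin{equation}\label{eq}
\MM(\phi):=\dd_\mu\bigg(\frac{\dd^\mu\phi}{\sqrt{1+\la d\phi,d\phi\ra}}\bigg)=0 .
\end{equation}
Small localized data give global smooth solutions (Brendle \cite{brendle}, Lindblad \cite{lindblad}).

For $d=1$ the singularities are well understood. A surface with smooth data stays smooth until it fails to be timelike (Jerrard, Novaga \& Orlandi \cite[Theorem 3.1]{JNO}). Generically it then emits a pair of travelling cusps (Nguyen \& Tian \cite{NT}). Paxton \cite{paxton} proved that there is no $C^2$ extension through the singularity, and raised the question of $C^1$ extensions. He gave examples in which a $C^1$ extension exists and is null on the singular set, which in one family is a lattice of points. He also showed that data of small slope evolve smoothly for all time, without any assumption of decay.

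For $d\geq2$, singularity formation has been studied by Eggers, Hoppe, Hynek \& Suramlishvili \cite{EHHS}, Wong \cite{wong} and Bahouri, Marachli \& Perelman \cite{BMP}. In these works the hypersurface ceases to be timelike or immersed, or its tangent plane has no limit. One may ask whether some such degeneration is necessary, and whether a membrane can recover from a singularity. Our main result answers both questions.

\begin{thm}\label{main}
Let $d\geq2$, $n\in\mathbb N$ and $\delta_0>0$. There exist $R,T>0$ and a function $\phi\in C^1(\RR^{1+d})$, supported in $\{|x|\leq|t|+R\}$, such that:
\begin{enumerate}
\item[(i)] $\phi$ is $C^\infty$ on $\RR^{1+d}\setminus\{0\}$, and solves \eqref{eq} there.
\item[(ii)] $|\dd\phi|\leq\delta_0$ everywhere and $\dd\phi(0)=0$. On $\{t=\pm T\}$, all derivatives of $\phi$ of order at most $n$ are bounded by $\delta_0$.
\item[(iii)] The scalar curvature of the graph is unbounded along a sequence which tends to $0$ inside the past light cone of $0$, and along another inside the future light cone.
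\end{enumerate}
\end{thm}

\begin{rem}
The graph is a properly embedded, uniformly timelike $C^1$ hypersurface. Since $\dd\phi$ is bounded, \eqref{eq} and the conservation laws for energy and momentum hold weakly across the origin. So the Cauchy evolution from $\{t=-T\}$ is $C^2$ inextendible at time $0$, but it has a timelike $C^1$ extension, and this extension is smooth for all $t>0$. The last property does not follow from blow-up by time reversal: the data at $t=0$ are singular, and must evolve smoothly in both time directions.
\end{rem}

\begin{rem}
By the results recalled above, the hypothesis $d\geq2$ is necessary. Also, Ai, Ifrim \& Tataru \cite{AIT} proved that a solution may be continued while $\int\|\dd\phi\|^2_{B^{1/2}_{\infty,2}}dt$ is finite. So $C^1$ cannot be replaced by $C^{1,\alpha}$ with $\alpha>\frac12$.
\end{rem}

In light-cone coordinates, \eqref{eq} describes the potential flow of a Chaplygin gas (Bordemann \& Hoppe \cite{BH}). We deduce:

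\begin{cor}\label{gas}
For $d\geq2$ the Euler equations with pressure $p=-1/\rho$ have continuous irrotational solutions $(\rho,v)$ on $\RR^{1+d}$ which are arbitrarily close to $(1,0)$ in $L^\infty$, equal to $(1,0)$ outside a compact set at each time, and smooth except at the origin. The gradient of $(\rho,v)$ is unbounded as $t\nearrow0$.
\end{cor}

Majda \cite[p.~89]{majda} conjectured that for totally linearly degenerate systems, such as this one, smooth data never produce a blow-up of derivatives unless the solution itself blows up. See \cite{DXY,GY} for recent positive results and \cite{KWZ,NS} for breakdown in one dimension. The part $t<0$ of Corollary \ref{gas} shows that this cannot hold for all data.

\begin{rem}
Our solutions are very special. We make no claim about generic data or about uniqueness of the continuation. Nor do we address the question in \cite{wong} of whether a closed hypersurface can evolve smoothly for all time.
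\end{rem}

Let us describe the proof. A wave of slope $\eps$ and wavelength $1$ slows down a light ray crossing it by about $\eps^2$. We build such a wave, the \emph{lens}, which pulls neighbouring wave fronts apart at an exponential rate along one null line. In a time of order $\eps^{-2}\log\lambda$ it stretches a thin \emph{signal} by a factor $\lambda$, and $\lambda$ may be any power of $1/\eps$. The signal is a much smaller copy of the lens, boosted so that it radiates into a narrow pencil around that line. Iterating, we obtain a sequence of lenses shrinking to the origin, each regularizing the next. Every lens has one part in the future and one in the past, so the solution is regularized in both directions. The main difficulties are to keep the whole pencil inside the lens, in spite of the exponential instability, and to prevent the lens from compressing other waves.

The strategy of an infinite sequence of layers, each amplifying the next, comes from work on fluids; see C\'ordoba, La\'in-Sanclemente \& Mart\'inez-Zoroa \cite{CLM} and Zheng \cite{zheng}. See Tao \cite{tao} for a cascade in a semilinear wave system. The stretching is an analogue of the red-shift at a horizon \cite{DR}. We also use the lens transform \cite{niederer}, progressing wave expansions \cite{lax} and Alinhac's ghost weight \cite{alinhac}.

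{\bf Structure of the paper.} Section \ref{prelim} fixes notation. In Section \ref{lenssec} we construct the lens and prove an energy estimate for it. In Section \ref{stepsec} we pass a signal through the lens (Proposition \ref{step}). In Section \ref{proofsec} we iterate this step and prove Theorem \ref{main} and Corollary \ref{gas}.

\section{Preliminaries}\label{prelim}

\subsection{Maximal hypersurface equations}
Write $X=(t,x)$ and let $\eta$ be the Minkowski metric. The induced metric is $g_\phi=\eta+d\phi\otimes d\phi$. Put
\[
J_\phi=(1+\la d\phi,d\phi\ra)^{1/2},\qquad G_\phi^{\mu\nu}=J_\phi^2\eta^{\mu\nu}-\dd^\mu\phi\,\dd^\nu\phi,\qquad a_\phi=J_\phi^{-3}G_\phi=J_\phi^{-1}g_\phi^{-1}.
\]
Then $\MM(\phi)=a_\phi^{\mu\nu}\dd_\mu\dd_\nu\phi$, and the linearization of $\MM$ at $\phi$ is $L_\phi v=\dd_\mu(a_\phi^{\mu\nu}\dd_\nu v)$. We will use linear degeneracy in the following form:
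\begin{equation}\label{degenerate}
G_\phi(\xi,\xi)\text{ is unchanged when a multiple of $\xi$ is added to $d\phi$.}
\end{equation}
Equation \eqref{eq} is invariant under the Lorentz group, including $X\mapsto-X$, and under $\phi\mapsto\lambda^{-1}\phi(\lambda\,\cdot)$. Its speed of propagation is at most $1$. For $k>\frac d2+1$ it is locally well posed for Cauchy data $\phi[t]=(\phi,\dd_t\phi)(t)\in H^{k+1}\times H^k$ of small slope. The solution continues, and keeps any higher regularity, while $\dd\phi$ is small and $\dd^2\phi$ is bounded \cite{hormander}.

We write $\|v\|_j=\sum_{|\alpha|\leq j+1}\|\dd^\alpha v(t)\|_{L^2(\RR^d)}$, where the derivatives are taken in spacetime. For a symmetric tensor $a$, the energy current $\JJ^\mu[v]=-a^{\mu\nu}v_\nu v_t+\frac12(\dd_t)^\mu a(dv,dv)$ satisfies
\begin{equation}\label{current}
\dd_\mu\JJ^\mu[v]=-v_t\,\dd_\mu(a^{\mu\nu}v_\nu)+\tfrac12(\dd_ta)(dv,dv).
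\end{equation}

\subsection{Null and compactified coordinates}
Let $s=(t+x^1)/\sqrt2$, $u=(t-x^1)/\sqrt2$ and $y=(x^2,\dots,x^d)$, so that $\Box=-2\dd_s\dd_u+\Delta_y$. Write $\la u\ra=(1+u^2)^{1/2}$ and $m=\frac{d-1}2\geq\frac12$, and define
\[
\tau=\arctan u,\qquad \Omega=\cos\tau=\la u\ra^{-1},\qquad Y=\Omega y,\qquad S=s-\tfrac12u|Y|^2 .
\]
One computes
\begin{gather}
\begin{gathered}\label{fields}
\dd_s=\dd_S,\qquad \dd_y=\Omega\dd_Y-\sin\tau\,Y\dd_S,\\
\dd_u=\Omega^2\dd_\tau-\Omega\sin\tau\,Y\cdot\dd_Y-\tfrac12\cos2\tau\,|Y|^2\dd_S,
\end{gathered}\\
\sqrt2\,t=S+u(1+\tfrac12|Y|^2),\qquad t^2-|x|^2=2uS-|Y|^2 .\label{ids}
\end{gather}
Put $\widetilde\Box=-2\dd_S\dd_\tau+|Y|^2\dd_S^2+\Delta_Y$. Then $\eta^{-1}$ is $\Omega^2$ times the principal part of $\widetilde\Box$, and $\Box(\Omega^mp)=\Omega^{m+2}\widetilde\Box p$. In particular $\la d(\Omega^ip),d(\Omega^jq)\ra$ is $\Omega^{i+j+1}$ times a regular bilinear expression. Since
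\begin{equation}\label{cubic}
J_\phi^3\MM(\phi)=\Box\phi+\la d\phi,d\phi\ra\Box\phi-\tfrac12\big\la d\phi,d\la d\phi,d\phi\ra\big\ra
\end{equation}
and $2m$ is an integer, for $\phi=\Omega^mp$ we get
\begin{equation}\label{compact}
J_\phi^3\MM(\phi)=\Omega^{m+2}\big(\widetilde\Box p+\mathcal N(p)\big).
\end{equation}
Here $\mathcal N$ is a cubic differential expression whose coefficients are independent of $S$, polynomial in $Y$, and smooth on the closed interval $|\tau|\leq\frac\pi2$.

\subsection{Parameters}
To each integer $k\geq k_0:=2d+8$ we attach three integers, all nondecreasing in $k$. First $N$ is chosen large in terms of $k$, then $B=N+k+100$, and then $A$ is chosen large in terms of $k$, $N$ and $B$. A \emph{level} is a pair $(k,\eps)$, where $\eps>0$ is small in terms of all of these. We set
\[
\lambda=\eps^{-A},\qquad D=\eps^{-4},\qquad R=\eps^{-5},\qquad \beta=\eps^{-6},\qquad T=\eps^{-7}.
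\]
The letter $C$ denotes constants independent of $\eps$. \emph{The symbols $\lesssim$ and $O(\cdot)$ allow in addition a power of $\log(1/\eps)$.}

\section{Construction of a lens}\label{lenssec}

\subsection{A one-sided profile}
The function $e^{-is}\Psi(u,y)$ solves the wave equation precisely when
\begin{equation}\label{schr}
2i\Psi_u+\Delta_y\Psi=0 .
\end{equation}
The rate at which this wave stretches wave fronts will be proportional to $\dd_u|\Psi|^2$. This has mean zero in $y$, but its negative part can be made uniformly small.

\begin{lem}\label{profile}
There is a solution $\Psi$ of \eqref{schr}, Schwartz in $y$, such that $\Psi(0,y)=e^{i\vartheta(y)}$ for $|y|\leq1$, with $\vartheta$ real and radial, and
\[
\gamma:=\dd_u|\Psi|^2(0,0)=-\Delta\vartheta(0)>0,\qquad \dd_u|\Psi|^2\geq-\gamma/A\quad\text{everywhere.}
\]
\end{lem}
\begin{proof}
Let $\mathcal U(u)$ be the propagator of \eqref{schr}. Take a real radial $\vartheta_0\in C_c^\infty$ with $\Delta\vartheta_0(0)=-1$, and put $F=-\Rea\,\mathcal U(u)\Delta\vartheta_0$. Then $F(0,0)=1$, $|F|\leq C_0$, and $F\to0$ at infinity. Fix $n>2A(C_0+1)$. The set $\{F\leq-1/n\}$ is compact and omits the origin. So for large $M$ its images under the dilations $(u,y)\mapsto(M^{-2j}u,M^{-j}y)$, $1\leq j\leq n$, are disjoint. Put $\vartheta_1=\sum_jM^{-2j}\vartheta_0(M^jy)$. Then
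\[
F_1:=-\Rea\,\mathcal U(u)\Delta\vartheta_1=\sum_{j=1}^nF(M^{2j}u,M^jy)
\]
equals $n$ at the origin and is at least $-C_0-1$ everywhere.

Let $\Psi(0,y)=\zeta(y/\rho)e^{ic\vartheta_1(y)}$, where $\zeta\in C_c^\infty$ equals $1$ near $0$. For large $\rho$ this is $\zeta(y/\rho)+ic\vartheta_1$, plus a function independent of $\rho$ whose Schwartz seminorms are at most $Cc^2$. As $\rho\to\infty$, the function $\mathcal U(u)\zeta(\cdot/\rho)$ stays bounded and tends to $1$ locally uniformly, and its Laplacian tends to $0$ uniformly. Since $\dd_u|\Psi|^2=-\Ima(\bar\Psi\Delta\Psi)$, we obtain $\big|\dd_u|\Psi|^2-cF_1\big|\leq Cc^2+o(1)$ uniformly. Take $c$ small and then $\rho$ large.
\end{proof}

\subsection{The lens and its wave front}
Put
\[
\ell=\frac{\log\lambda}{2\gamma},\qquad \kappa=\frac{\eps^2}{\ell},\qquad \chi=\sech\sigma,\qquad u_0=\ell(1+\tanh\sigma).
\]
The slow variable $\sigma$ stands for $\kappa(S-D)$ in functions on spacetime, and for $\kappa(s-D)$ in functions of $(s,y)$. The leading terms of the lens and of its wave front are
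\begin{align*}
P_1&=2\eps\chi\Rea\big(e^{-is}\Psi(u-u_0,y)\big),\\
h_1&=\frac{|y|^2}{2s}+u_0-\eps^2\chi^2\big(\tfrac12\sin2(s-\vartheta)+2\vartheta\big).
\end{align*}
The first term of $h_1$ describes the light cone of the origin.

\begin{prop}\label{lens}
There are a smooth function $P^+$ on $\RR^{1+d}$, a number $r_0>0$ independent of $\eps$, and a smooth function $h(s,y)$ on $\{D/4\leq s\leq2D,\ |y|\leq r_0\}$, with the following properties. Each bound holds for all derivatives and all $r$.
\begin{enumerate}
\item[(a)] $P^+$ is supported in $\{|S-D|\leq D/4,\ |Y|\leq\eps^{-1/B}\}$. In the variables $(S,\tau,Y)$,
\[
\Omega^{-m}P^+=O(\eps\chi\la Y\ra^{-r}),\qquad \Omega^{-m}(P^+-P_1)=O(\eps^3\chi^{1/2}\la Y\ra^{-r}).
\]
\item[(b)] $\MM(P^+)=O(\lambda^{-A})$.
\item[(c)] $h=h_1+O(\eps^4\chi)$, and $h=|y|^2/2s$ for $s\leq D/2$. With $w=u-h$, we have $G_{P^+}(dw,dw)=O(\lambda^{-A})$ on $\{w=0\}$.
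\end{enumerate}
\end{prop}
\begin{proof}
We restrict $\sigma$ to $|\sigma|\leq\kappa D/2$ and, on the front, $y$ to the unit ball. Both ranges are shrunk slightly at each of finitely many steps. Let $\mathcal P^j$ be the class of real finite sums
\[
\Omega^m\sum_{n\text{ odd}}e^{-inS}p_n(\sigma,\tau,Y)
\]
in which all derivatives of $p_n$ are $O(\eps^j\chi\la Y\ra^{-r})$ for all $r$. Let $\mathcal H^j$ be the class of functions $f(s,\sigma,y)$ which are $\pi$-periodic in $s$, and all of whose derivatives are $O(\eps^j\chi^2)$.

With $\sigma$ frozen, $\widetilde\Box$ acts on $p_n$ as $2in\dd_\tau+\Delta_Y-n^2|Y|^2$. The evolution in $\tau$ for this harmonic oscillator preserves the Schwartz class. Unfreezing $\sigma$ gives terms which are smaller by a factor $\kappa\leq C\eps^2$. This has two consequences.
\begin{enumerate}
\item[(1)] Given $F\in\Omega^2\mathcal P^j$, there is $\dot P\in\mathcal P^j$ with $\Box\dot P-F\in\Omega^2\mathcal P^{j+2}$.
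\item[(2)] Let $\dot\Psi(\sigma;u,y)$ solve \eqref{schr}, with data at $u=u_0(\sigma)$ which have fixed compact support and derivatives $O(\eps^j\chi)$. Then $\dot P=2\Rea(e^{-is}\dot\Psi)$ lies in $\mathcal P^j$, and $\Box\dot P\in\Omega^2\mathcal P^{j+2}$.
\end{enumerate}
For (2), note that $|u_0|\leq2\ell$, so the Schwartz seminorms of $\dot\Psi$ at $u=\tau=0$ are $O(\eps^j\chi)$. In particular $P_1\in\mathcal P^1$.

On $\{u=h\}$ the quantity $G_P(dw,dw)$ equals
\[
E(P,h)=J_P^2\,(2h_s+|h_y|^2)-(P_s-h_sP_u+h_y\cdot P_y)^2 .
\]
We claim that for each odd $j\geq3$ there are $P\in P_1+\mathcal P^3$ and $h\in h_1+\mathcal H^4$ with
\[
J_P^3\MM(P)\in\Omega^2\mathcal P^j,\qquad E(P,h)\in\mathcal H^{j+1}.
\]
For $j=3$ take $(P_1,h_1)$. The first condition follows from \eqref{compact} and (2). For the second, $|y|^2/2s$ solves $2h_s+|h_y|^2=0$. On the front $P_s=-2\eps\chi\sin(s-\vartheta)+O(\eps^3\chi)$, and $\dd_su_0=\eps^2\chi^2$. So the remaining part of $2h_s$ equals $P_s^2$ modulo $\mathcal H^4$.

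To pass from $j$ to $j+2$, first use (1) to improve $\MM(P)$. By \eqref{compact} the change in the cubic term lies in $\Omega^2\mathcal P^{j+2}$, and $E$ remains in $\mathcal H^{j+1}$. Let $\bar E(\sigma,y)$ be the mean of $E$ in the periodic variable. Next add the function $\dot P$ from (2) whose data equal $\bar Ee^{i\vartheta}/(4\eps\chi)$ near $y=0$. Modulo $\mathcal H^{j+3}$ this changes $E$ by $-2\bar E\sin^2(s-\vartheta)$, and so removes its mean. Finally add to $h$ a function $\dot h\in\mathcal H^{j+1}$ for which $2\dd_s\dot h$ cancels the part of $E$ with mean zero. All other effects of $\dot h$ carry a further factor $O(\eps^2)$. This proves the claim.

Stop when $j\geq A^2$. Multiply $P$ by cut-offs in $(S-D)/D$ and $\eps^{1/B}Y$. For $|s-D|\geq D/8$, interpolate between $h$ and the exact null cones $|y|^2/2s$ (in the past) and $|y|^2/2s+2\ell$ (in the future). Where these modifications act, $\chi^{1/2}$ or a power of $\la Y\ra^{-1}$ is smaller than any given power of $\eps$. The proposition follows.
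\end{proof}

The \emph{lens} of level $(k,\eps)$ is the even function
\[
P=P^++P^-,\qquad P^-(X)=P^+(-X).
\]
Since $S$ is odd, the two supports are disjoint, and $\MM(P)=O(\lambda^{-A})$. By \eqref{ids}, $P$ is supported in $\{|x|\leq|t|+4D\}$ and vanishes for $|X|\leq D^{1/2}$. By \eqref{fields} and \eqref{ids},
\begin{equation}\label{decay}
\dd^\alpha P=O(\eps),\qquad \dd^\alpha P=O(\eps t^{-1/2})\quad\text{for }t\geq2D .
\end{equation}

Put $b=-\frac12a_{P^+}^{uu}$ and $\varpi=\chi\la u\ra^{-1}\la Y\ra^{-2}$. All derivatives of $a_{P^+}-\eta^{-1}$ are $O(\eps^2\varpi)$. To leading order $b=\frac12P_s^2=\eps^2\chi^2\big(|\Psi|^2-\Rea(e^{-2is}\Psi^2)\big)$, and hence
\begin{equation}\label{rate}
\dd_ub=\eps^2\chi^2\,(\dd_u|\Psi|^2)(u-u_0,y)+\dd_sq+O(\eps^4\varpi).
\end{equation}
Here $q=\frac12\eps^2\chi^2\Ima\big(e^{-2is}\dd_u(\Psi^2)\big)$, and all derivatives of $q$ are $O(\eps^2\varpi)$.

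Near the front $P^-$ vanishes, and we use the coordinates $(s,y,w)$, which have unit Jacobian. On $\{w=0\}$ put $V^i=a_P^{wi}$, where $i$ runs over the coordinates $s$ and $y$, and put $K=\dd_wa_P^{ww}$. Let $y(s,\theta)$ be the integral curve of $V$ with $y=s\theta/D$ for $s\leq D/2$. Along it define
\[
\Gamma(s,\theta)=\int_{D/4}^s\frac{K}{2V^s}\,ds .
\]

\begin{lem}[Stretching]\label{stretch}
For $|\theta|\leq2\eps$ we have $V^s=-1+O(\eps^2)$ and $y=s\theta/D+O(\eps^2)$, with all derivatives. Moreover $\Gamma=\gamma u_0+O(\eps)$, and all derivatives of $\Gamma$ are $O(1)$.
\end{lem}
\begin{proof}
From the formula for $a_P$ we get $V^s=-1+O(\eps^2\chi)$ and
\[
\frac{dy}{ds}=h_y-P_sP_y+O(\eps^4\chi)=\frac ys-\eps^2\chi^2\,\vartheta_y\cos2(s-\vartheta)+O(\eps^4\chi).
\]
The term $2\vartheta$ in $h_1$ was chosen so that no mean term appears here. The variable $\hat y=\frac Ds\big(y+\frac12\eps^2\chi^2\vartheta_y\sin2(s-\vartheta)\big)$ satisfies $d\hat y/ds=O(\eps^4\chi)$, with all derivatives. Since $\int\chi\,ds\lesssim\eps^{-2}$, the claim for $y$ follows.

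Similarly $K/2V^s=\dd_ub+O(\eps^4\chi)$. Insert \eqref{rate} and integrate. The term $\dd_sq$ contributes $O(\eps^2)$. As $y=O(\eps)$ and $h-u_0=O(\eps^2)$, the main term is $\eps^2\chi^2(\gamma+O(\eps))$, and its integral is $\gamma u_0+O(\eps)$. The derivatives of $\Gamma$ are bounded in the same way.
\end{proof}

Since $u_0$ increases from $0$ to $2\ell$, the total stretching factor $e^\Gamma$ is comparable to $\lambda$.

\subsection{An energy estimate}
The usual energy estimate for $L_P$ loses a power of $\lambda$. By Lemma \ref{profile}, we lose only a power of $1/\eps$ which does not depend on $A$.

\begin{lem}\label{energy}
Let $I=[t_1,t_2]\subseteq[0,T]$ and $a=a_P+e$, where $e$ is symmetric, $|e|\leq\eps$ and $\int_I(\|e\|_{L^\infty}+\|\dd e\|_{L^\infty})\,dt\leq1$. Let $v$ be supported in $\{|x|\leq\eps^{-8}\}$. For multi-indices $|\alpha|=j$ in $(s,u,y)$ put
\[
F_\alpha=\dd_\mu(a^{\mu\nu}\dd_\nu\dd^\alpha v)+\sum_\rho\alpha_\rho(\dd_\rho a^{\mu\nu})\,\dd_\mu\dd_\nu\dd^{\alpha-1_\rho}v .
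\]
Then, with $c_j$ depending only on $j$ and $d$,
\[
\sup_I\|\dd^{j+1}v\|_{L^2}\leq\eps^{-c_j}\Big(\|\dd^{j+1}v(t_1)\|_{L^2}+\sum_\alpha\|F_\alpha\|_{L^1L^2}\Big).
\]
\end{lem}
\begin{proof}
By \eqref{ids}, for $t\geq0$ the derivatives of $a_{P^-}-\eta^{-1}$ are $O(\eps^2(t+D)^{-1})$. So this tensor may be absorbed into $e$.

Let $v_*=\dd_u^{j+1}v$. Let $\EE$ be the sum of the squares of all derivatives of order $j+1$, and let $\bar\EE=\EE-v_*^2$. Put $\JJ=\sum_\alpha\JJ[\dd^\alpha v]$. For $a=\eta^{-1}$ we have
\[
\JJ^u\geq\tfrac13\bar\EE,\qquad |\sqrt2\JJ^s-v_*^2|\leq C\bar\EE,\qquad |\JJ^y|\leq C(\bar\EE\EE)^{1/2}.
\]
In \eqref{current} for $\dd^\alpha v$, the terms involving $a_{P^+}$ in which both factors are $v_*$ add up to $-2^{-1/2}\big((2j+1)b_u+b_s\big)v_*^2$. We use the weight
\[
\omega=(2j+1)q+b-\eps\arsinh u,
\]
which is bounded by $1$ on the support of $v$. This gives
\begin{align*}
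\exp(-\omega)\,\dd_\mu\big(\exp(\omega)\JJ^\mu\big)\leq{}&-\tfrac{2j+1}{\sqrt2}(b_u-q_s)v_*^2-\tfrac\eps3\la u\ra^{-1}\bar\EE+O(\eps^2\varpi)(\bar\EE\EE)^{1/2}\\
&+\big(O(\eps^3\varpi)+C|e|+C|\dd e|\big)\EE+C|F|\EE^{1/2}.
\end{align*}
By Cauchy--Schwarz, the second and third terms on the right add up to at most $O(\eps^3\varpi)\EE$.

Let $t_*=\sqrt2t-D$. By \eqref{ids}, at each point either $|S-D|\geq|t_*|/2$ or $\la u\ra\la Y\ra^2\geq|t_*|/2$. Hence $\int_I\sup_x\varpi\,dt\lesssim\eps^{-2}$. By \eqref{rate} and Lemma \ref{profile}, we also get
\[
-(b_u-q_s)\leq\frac\gamma A\eps^2\sech^2(\kappa t_*/2)+O(\eps^2\la t_*\ra^{-1})+O(\eps^4\sup_x\varpi).
\]
The time integral of the right-hand side is at most $4\gamma\ell/A+o(1)=2\log(1/\eps)+o(1)$. Gronwall's inequality completes the proof.
\end{proof}

Note that $F_\alpha$ differs from $\dd^\alpha\dd_\mu(a^{\mu\nu}\dd_\nu v)$ only by terms with at most $j$ derivatives on $v$. When $e=0$, induction on $j$ therefore gives, for a larger $c_j$,
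\begin{equation}\label{smoothest}
\sup_I\|v\|_j\leq\eps^{-c_j}\Big(\|v\|_j(t_1)+\sum_{|\alpha|\leq j}\|\dd^\alpha L_Pv\|_{L^1L^2}\Big).
\end{equation}

\section{Passing a signal through the lens}\label{stepsec}

\subsection{The signal}
Fix a level $(k,\eps)$ and a second level $(k',\eps')$, with $k'\in\{k,k+1\}$ and $\eps'=\eps^B$. Objects belonging to the second level carry a prime. Note that $\beta\leq\eps'^{-1/10}$ and $\lambda'\geq\lambda^B$.

We write $f\lessapprox g$ if $f\leq C\eps'^{-c}g$, where $c$ is independent of $A$, $A'$ and $B'$. Only finitely many such inequalities are used, and their number does not depend on $A$. So, by our choice of $A$, each of the factors $C\eps'^{-c}$ is less than any prescribed small power of $\lambda$.

Relate the two coordinate systems by
\[
X'=\Lambda X,\qquad (s',u',y')=\lambda\,(\beta u,\ s/\beta,\ y).
\]
This is a Lorentz transformation composed with a dilation. The incoming signal is $\pin=\lambda^{-1}P'\circ\Lambda$. Put
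\[
t_1=\lambda^{-1}\eps'^{-6},\qquad \KK'=\{|t|\leq t_1\}\cap\{|x'|\leq|t'|+R'\}.
\]
If $t'\geq0$ and $|x'|\leq t'+R'$, then $s',u'\geq-R'$, and so
\[
\beta^{-1}t'-\beta R'\leq\lambda t\leq\beta t'+\beta R'.
\]
Using also the symmetry $X\mapsto-X$, we see that $|t'|\leq T'$ on $\KK'$. So $\KK'$ is a compact neighbourhood of the origin, of diameter $\lessapprox\lambda^{-1}$. We also see that
\begin{equation}\label{late}
t'\geq\lambda t/2\beta\geq2D'\qquad\text{on }\{t\geq t_1,\ |x'|\leq|t'|+R'\}.
\end{equation}

Let $\hat P$ be the solution of \eqref{eq} on $\{|t|\leq t_1\}$ with $\hat P[0]=P[0]$. As $t_1\leq1$, it exists by the standard energy estimate, and $\|\hat P-P\|_k\lessapprox\lambda^{-A}$. It is smooth and even, and it vanishes near $\KK'$. Let $\FF$ be the set of Cauchy data on $\{t=t_1\}$ which are supported in $\KK'$ and have norm at most $\lambda^{-N}$ in $H^{k+1}\times H^k$.

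\begin{prop}\label{step}
Let $\mathbf f\in\FF$. The solution $\phi$ of \eqref{eq} with $\phi[t_1]=(\hat P+\pin)[t_1]+\mathbf f$ exists for $t_1\leq t\leq T$. It is bounded in $H^{k+1}$ uniformly in $\mathbf f$, and it is supported in $\{|x|\leq t+5D\}$. Moreover:
\begin{enumerate}
\item[(a)] $|\phi|+|\dd\phi|\leq\eps^{1/2}$;
\item[(b)] $\|\phi-P\|_k\leq\lambda^{-1}$ for $2D\leq t\leq T$;
\item[(c)] the scalar curvature has absolute value at least $\eps^3$ at some point with $y=0$ and $1\leq s,u\leq2D$.
\end{enumerate}
\end{prop}

We begin by describing $\pin$ for $t\geq t_1$. By \eqref{decay} and \eqref{late},
\begin{equation}\label{pinbound}
|\dd^j\pin|\lesssim\eps'\beta^{j+1/2}\lambda^{j-3/2}t^{-1/2}.
\end{equation}
On its support $|S'|\leq\frac54D'$, $|Y'|\leq\eps^{-1}$ and $u'\geq1$. Where $s\leq D/2$, a computation gives
\begin{equation}\label{farfield}
u'=\frac{\lambda s}\beta,\qquad Y'=\frac{\lambda y}{\la u'\ra},\qquad S'=\lambda\beta\Big(u-\frac{|y|^2}{2s}\Big)+\frac{|Y'|^2}{2u'} .
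\end{equation}
Hence this part of the support lies in $\{|y|\leq2\eps s/D,\ |u-|y|^2/2s|\lessapprox\lambda^{-1}\}$, where $P$ vanishes.

\subsection{An approximate solution}
In this subsection functions are considered on $\{s\geq D/4,\ t\leq T\}$. Define
\begin{align*}
U&=\{D/4\leq s\leq2D,\ |\theta|\leq2\eps,\ |w|\leq1\},\\
W&=\{s\geq D/4,\ t\geq D/8,\ |x|\leq t+D\}.
\end{align*}
Then $U\subset W\cap\{t<2D\}$, and $W$ contains its own causal future. The thickness of the signal is measured by
\[
\varrho=|w|+\delta(s),\qquad \delta(s)=\lambda^{-1}e^{\gamma u_0}\in[\lambda^{-1},1].
\]
We say that $f$ has \emph{order} $j$ on $U$ if, in the coordinates $(s,y,w)$,
\[
|\dd_w^i\dd_{s,y}^\alpha f|\lessapprox\varrho^{\,j-i}.
\]
Let $\II^j$ be the class of functions of order $j$ supported in $U$. Let $\BB$ be the class of functions supported in $W$ whose derivatives are $\lessapprox1$, and put $\XX^j=\II^j+\BB$. Orders add under multiplication, $\II^{j-1}\subset\lambda\II^j$, and functions in $\BB$ have order $0$. By \eqref{farfield} and Proposition \ref{lens}(a), we have $\pin\in\lambda^{-3/2}\II^0$ for $s\leq D/2$.

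Only finitely many derivatives are ever needed. Each assertion below means that for every $r$ there is $r'$, depending only on $r$ and $d$, such that bounds on $r'$ derivatives in the hypothesis give bounds on $r$ derivatives in the conclusion. We call $f\in\XX^j$ \emph{admissible} if both of its parts extend smoothly by zero to $s<D/4$.

\begin{lem}\label{linear}
Given an admissible $f\in\XX^{-1}$, there is an admissible $v\in\XX^0$ with $L_Pv-f\in\lambda^{-1}\XX^{-1}$. If $f\in\II^{-1}$, then $v-\mathcal Gf\in\XX^1$, where $\mathcal G$ is defined in \eqref{param} below.
\end{lem}
\begin{proof}
Expand the coefficients of $L_P$ about $w=0$:
\begin{equation}\label{expand}
L_P=\dd_w\mathcal T+a_P^{ww}|_{w=0}\,\dd_w^2+\mathcal R,\qquad \mathcal T=2V^i\dd_i+Kw\dd_w+\dd_iV^i .
\end{equation}
Here $\mathcal R$ is built from $w\dd_w$, $\dd_s$ and $\dd_y$, so it preserves each $\II^j$. In the coordinates $(s,\theta,z)$ with $z=we^{-\Gamma}$, we have
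\[
\mathcal T=2V^sH^{-1}\dd_sH,\qquad H=|V^s\det(\dd y/\dd\theta)|^{1/2}.
\]
By Lemma \ref{stretch}, $H^{\pm1}$ and their derivatives are $O(1)$. Define
\begin{equation}\label{param}
\mathcal Gf=\zeta_UH^{-1}\int_{D/4}^s\frac H{2V^s}\Big(\int_0^wf\,dw\Big)ds ,
\end{equation}
where the outer integral is taken at fixed $(\theta,z)$. The cut-off $\zeta_U(s,w)$ equals $1$ when $|w|\leq\frac12$ and $s\leq\frac74D$, and vanishes unless $|w|<1$ and $s<2D$.

Let $j\geq-1$. The inner integral raises the order by one, up to a factor $\log\lambda$. By Lemma \ref{stretch}, $\varrho$ is comparable to $e^{\gamma u_0}(|z|+\lambda^{-1})$, which is nondecreasing in $s$. Also $\varrho\dd_w$ is comparable to $(|z|+\lambda^{-1})\dd_z$. So the outer integral preserves nonnegative orders, and $\mathcal G$ maps $\II^j$ to $\II^{j+1}$. Where $\zeta_U\neq1$ we have $\varrho\geq\frac12$. Hence $\dd_w\mathcal T\mathcal Gf-f\in\BB$.

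Let $f_0$ be the part of $f$ in $\II^{-1}$. Put $f_{i+1}=-\mathcal R\mathcal Gf_i\in\II^i$ and $v^c=\sum_{i<n}\mathcal Gf_i$. For large $n$, the remainder $f_n$ lies in $\BB$ with as many derivatives as we need. Thus
\[
f-L_Pv^c=f^s-a_P^{ww}|_{w=0}\,\dd_w^2v^c,\qquad f^s\in\BB .
\]
By Proposition \ref{lens}(c) the last term lies in $\lambda^{-1}\II^{-1}$. Solve $L_Pv^s=f^s$ with zero data at $t=t_1$. By \eqref{smoothest}, Sobolev embedding and finite speed of propagation, $v^s\in\BB$. Take $v=v^c+v^s$.
\end{proof}

\begin{lem}\label{nonlinear}
If $\psi\in\lambda^{-3/2}\XX^0$ and $j\leq0$, then $L_{P+\psi}-L_P$ maps $\XX^j$ to $\lambda^{-3/2}\XX^{j-2}$, which is contained in $\lambda^{-1/2}\XX^{j-1}$.
\end{lem}
\begin{proof}
The terms involving only the parts in $\BB$ lie in $\lambda^{-3/2}\BB$. The others are supported in $U$. There $d\psi$ is $\lambda^{-3/2}$ times a form of order $-1$, and in particular it is small. So each component of $\lambda^{3/2}(a_{P+\psi}-a_P)$ has order $-1$.

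The $ww$ component has order $0$. Indeed, by \eqref{degenerate}, $G_{P+\psi}(dw,dw)$ does not involve $\dd_w\psi$. The change in $J^{-3}$ is multiplied by $G_P(dw,dw)$, which has order $1$ by Proposition \ref{lens}(c). Now count the derivatives $\dd_w$ in $\dd_\mu\big((a_{P+\psi}-a_P)^{\mu\nu}\dd_\nu v\big)$.
\end{proof}

\begin{lem}\label{approx}
There is $\Phi=P+\psi^c+\psi^s$ on $\{t_1\leq t\leq T\}$ with the following properties. For $s\leq D/4$ we have $\psi^c=\pin$ and $\psi^s=0$. For $s\geq D/4$ we have $\psi^c\in\lambda^{-3/2}\II^0$ and $\psi^s\in\lambda^{-3/2}\BB$. Moreover $\|\MM(\Phi)\|_k\leq\lambda^{-N}$, and
\begin{equation}\label{sharp}
|\psi^c|+|\dd\psi^c|\lesssim\eps'\beta^2(\lambda t)^{-1/2}+\lambda^{-3/4},\qquad |\dd^2\psi^c|\lesssim\eps'\beta^3(\lambda/t)^{1/2}+\lambda^{1/8}.
\end{equation}
\end{lem}
\begin{proof}
Start with $\psi=\zeta(s)\pin$, where $\zeta$ decreases from $1$ to $0$ on $[D/4,D/2]$. Its support is disjoint from that of $P$, so
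\[
\MM(P+\psi)=\MM(P)+\zeta\MM(\pin)+f .
\]
The first two terms are negligible by Proposition \ref{lens}(b). The function $f$ is supported in $D/4\leq s\leq D/2$, and by Lemma \ref{nonlinear},
\[
f+2\zeta'\dd_w\pin\in\lambda^{-2}\II^{-1}.
\]
In particular $f\in\lambda^{-3/2}\II^{-1}$ is admissible.

Suppose the current error $f$ is admissible and lies in $\lambda^{-p}\XX^{-1}$, with $p\geq\frac32$. Lemma \ref{linear} gives $v\in\lambda^{-p}\XX^0$ with $L_Pv+f\in\lambda^{-p-1}\XX^{-1}$. Since
\[
\MM(P+\psi+v)-\MM(P+\psi)=\int_0^1L_{P+\psi+\iota v}\,v\,d\iota ,
\]
Lemma \ref{nonlinear} shows that the new error lies in $\lambda^{-p-1/2}\XX^{-1}$. After $2(N+k+3)$ steps we have the bound on $\MM(\Phi)$.

It remains to check \eqref{sharp}. The sum of the corrections equals $v_0=\mathcal G(2\zeta'\dd_w\pin)$ modulo $\lambda^{-3/2}\XX^1+\lambda^{-2}\XX^0$. Functions in the latter class have first derivatives $\lessapprox\lambda^{-1}$ and second derivatives $\lessapprox1$. By \eqref{param}, $\dd_w^jv_0$ is, for $j=1,2$ and up to errors from $\zeta_U$, a bounded average of the values of $\dd_w^j\pin$ on $D/4\leq s\leq D/2$. Since $t$ is comparable to $D$ on $U$, these derivatives obey \eqref{pinbound}. All other derivatives of $v_0$ of order at most two are absorbed by the last terms in \eqref{sharp}.
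\end{proof}

\subsection{The exact solution: Proof of Proposition \ref{step}}
\emph{Step 1: a change of coordinates.} The tensor $a_\Phi$ contains products $\dd P\,\dd\psi^c$, whose derivatives are too large for Lemma \ref{energy}. We remove them by measuring the signal along the normal to the graph of $P$. Let
\[
\Xi=g_P^{-1}dP,\qquad \tilde X=X+\psi^c\,\Xi,\qquad \Theta=\det\frac{\dd\tilde X}{\dd X}.
\]
The map $X\mapsto\tilde X$ is $C^1$ close to the identity, and equals the identity outside $U\cap\{D/2\leq s\leq3D/2\}$. A direct computation gives
\[
L_\Phi(\Theta v)=\tilde Lv+Qv,\qquad \tilde Lv=\tilde\dd_\mu(\tilde a^{\mu\nu}\tilde\dd_\nu v),
\]
where
\[
\tilde a=\Theta\,\frac{\dd\tilde X}{\dd X}\,a_\Phi\Big(\frac{\dd\tilde X}{\dd X}\Big)^{\!\top},\qquad Q=L_\Phi\Theta .
\]

Regard $\tilde a$ as a smooth function of $X$, $\psi^c$, $d\psi^c$ and $d\psi^s$. It equals $a_P(X)$ when the last three vanish, and there its derivative with respect to $\xi=d\psi^c$ is zero. Indeed, to first order in $\xi$, both $\Theta$ and $J_\Phi/J_P$ equal $1+\xi(\Xi)$, while
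\[
g_\Phi^{-1}=g_P^{-1}-\Xi\otimes g_P^{-1}\xi-g_P^{-1}\xi\otimes\Xi,\qquad \frac{\dd\tilde X}{\dd X}=\mathrm{Id}+\Xi\otimes\xi .
\]
Hence $e=\tilde a-a_P(\tilde X)$ satisfies
\[
|e|\lesssim|\psi^c|+|\dd\psi^c|+\|\psi^s\|_{C^2}=:\iota,\qquad |\dd e|\lesssim\iota\,(1+|\dd^2\psi^c|).
\]
By \eqref{sharp}, $|e|\ll\eps$ and $\int(\|e\|_{L^\infty}+\|\dd e\|_{L^\infty})\,dt\lesssim\eps'^2\beta^5+\lambda^{-1/8}$. So Lemma \ref{energy} applies to $\tilde L$.

Since $\Theta-1\in\lambda^{-3/2}\II^{-1}$, formula \eqref{expand} and Lemma \ref{nonlinear} give $Q\in\lambda^{-3/2}\II^{-2}$. In Steps 2 and 3, norms are taken in the coordinates $\tilde X$.

\emph{Step 2: the linear estimate at lowest order.} We claim that, for $v$ supported in $\{|x|\leq t+R\}$,
\begin{equation}\label{base}
\sup_t\|v\|_0\leq\lambda\big(\|v\|_0(t_1)+\|(\tilde L+Q)v\|_{L^1L^2}\big).
\end{equation}
Take Cauchy data and a source $F$ of total norm $1$. Let $v_0$ have these data and solve $\tilde Lv_0=F$. By Lemma \ref{energy}, $\|v_0\|_0\lessapprox1$. Let $\Pi$ be a spacetime mollifier at scale $\lambda^{-\nu}$, where $\nu>0$ is small and depends only on $d$. It is needed only on the support of $Q$.

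We have $|Q|\lessapprox\lambda^{-3/2}(|w|+\lambda^{-1})^{-2}$, so the $L^2$ norm of $Q$ on each line parallel to the $x^1$-axis is $\lessapprox1$. On such lines $\|f\|_{L^\infty}^2\leq2\|f\|_{L^2}\|f'\|_{L^2}$. It follows that
\[
\|Q(1-\Pi)v_0\|_{L^1L^2}\lessapprox\lambda^{-\nu/2}.
\]
For small $\nu$, as many derivatives of $\Pi v_0$ as we need are $\lessapprox\lambda^{1/8}$. As $\tilde X-X$ has order $0$, we get $Q\,\Pi v_0\in\lambda^{-3/8}\II^{-1}$. Lemmas \ref{linear} and \ref{nonlinear} now give an admissible $v_1\in\lambda^{-3/8}\XX^0$ with
\[
L_\Phi v_1+Q\,\Pi v_0\in\lambda^{-7/8}\XX^{-1}.
\]
Functions in $\XX^{-1}$ have $L^2$ norm $\lessapprox\lambda^{1/2}$ at each time. So $v_0+v_1/\Theta$ has the given data, its norm is $\lessapprox\lambda^{1/8}$, and it solves $(\tilde L+Q)v=F$ up to an error of norm at most $\frac12$ in $L^1L^2$. Repeat with this error and zero data, and sum the resulting series. By uniqueness for the linear Cauchy problem, this proves \eqref{base}.

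\emph{Step 3: the nonlinear problem.} Put $\phi=\Phi+\Theta v$. Equation \eqref{eq} becomes
\[
(\tilde L+Q)v=-\MM(\Phi)+n^{\mu\nu}\tilde\dd_\mu\tilde\dd_\nu v+n_0 .
\]
Here $n^{\mu\nu}$ and $n_0$ are smooth functions of $(\tilde X,v,\tilde\dd v)$, which vanish to first and second order respectively at $(v,\tilde\dd v)=0$. The derivatives of all coefficients, up to the order needed, are bounded by $\lambda^{C_k}$. In this step $C_k$ depends only on $k$ and $d$, because the factors hidden in $\lessapprox$ are at most $\lambda$.

At $t=t_1$ we have $v[t_1]=(\hat P-P)[t_1]+\mathbf f$. Using the equation for the higher time derivatives, we get $\|v\|_k(t_1)\leq\lambda^{C_k-N}$. Assume that $\|v\|_k\leq\lambda^{-N/2}$ on an interval starting at $t_1$. Then Lemma \ref{energy} applies with $a^{\mu\nu}=\tilde a^{\mu\nu}-n^{\mu\nu}$. For $1\leq|\alpha|=j\leq k$, Sobolev embedding gives
\[
\|F_\alpha\|_{L^2}\leq\lambda^{C_k}\big(\|v\|_{j-1}+\|v\|_k^2+\lambda^{-N}\big).
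\]
Start from \eqref{base}, with the source extended by zero beyond the interval, and use induction on $j$. We obtain
\[
\sup\|v\|_k\leq\lambda^{C_k}\big(\lambda^{-N}+\sup\|v\|_k^2\big).
\]
Now fix $N$ large in terms of $C_k$. This improves the assumption, so $\phi$ exists up to time $T$. It also ensures that $\|\phi-\Phi\|_k\leq\lambda^{-2}$.

\emph{Step 4: conclusion.} The support property follows from finite speed of propagation, and (a) follows from \eqref{decay} and \eqref{sharp}. For $t\geq2D$ we have $\Phi=P+\psi^s$, which gives (b).

For (c), let $\Upsilon=2\Rea(e^{-is}\Psi(u-\ell,y))$. Consider a point with $y=0$, $u=\ell$, $|s-D|\leq2\pi$ and $s\equiv\vartheta(0)+\frac\pi2$ modulo $2\pi$. There $\Upsilon_{ss}=0$, $\Upsilon_{sy}=0$ and $\Upsilon_{yy}=2\nabla^2\vartheta\neq0$. Therefore
\[
\Upsilon_{\mu\nu}\Upsilon^{\mu\nu}=2\Upsilon_{su}^2+|\Upsilon_{yy}|^2>0 .
\]
This remains true at $u=\ell+c_0$, for some $c_0>0$ independent of $\eps$. At the latter point $\varrho\geq c_0/2$, so $\dd^2\phi=\eps\,\dd^2\Upsilon+O(\eps^3)$. By the Gauss equation the scalar curvature is $-\eps^2\Upsilon_{\mu\nu}\Upsilon^{\mu\nu}+O(\eps^4)$. This proves (c). \qed

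\subsection{From one level to the next}

\begin{lem}\label{handover}
Let $\phi'$ be a solution given by Proposition \ref{step} at level $(k',\eps')$. Then the Cauchy data of $\lambda^{-1}(\phi'-P')\circ\Lambda$ on $\{t=t_1\}\cap\KK'$, extended by zero, belong to $\FF$. If $\phi'$ has data in $H^{j+1}\times H^j$ for some $j\geq k'$, then these data also lie in $H^{j+1}\times H^j$.
\end{lem}
\begin{proof}
The face $\{t=t_1\}\cap\KK'$ lies in $\{2D'\leq t'\leq T'\}$. Let $v=\phi'-P'$. By \eqref{decay} and Proposition \ref{step}(b), for $|\alpha|\leq k$ the function $\dd_\mu(a_{\phi'}^{\mu\nu}\dd_\nu\dd^\alpha v)$ is $O(\lambda'^{-1})$ in $L^2$ on each slice of constant $t'$ in this range. Integrate \eqref{current} for $\dd^\alpha v$ between $\{t'=2D'\}$ and $\{t=t_1\}$. The bulk terms are $O(T'\lambda'^{-2})$.

The hyperplane $\{t=t_1\}$ has conormal $\beta\,du'+\beta^{-1}ds'$, and $|a_{\phi'}-\eta^{-1}|\leq C\eps'\ll\beta^{-2}$. So the flux through it controls $\beta^{-2}|\dd\dd^\alpha v|^2$. Using the Poincar\'e inequality and returning to the coordinates $X$, we find that the data have norm at most $\lambda^{k+2}\lambda'^{-1}\leq\lambda^{-N}$. The same identity with $|\alpha|\leq j$ gives the last assertion.
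\end{proof}

\section{An isolated singularity: Proof of Theorem \ref{main}}\label{proofsec}

\subsection{Late times}
After the largest lens, the solution disperses.

\begin{lem}\label{global}
The solution in Proposition \ref{step} extends to all $t\geq T$, with $|\dd\phi|\leq\eps^{1/2}$.
\end{lem}
\begin{proof}
Let $Z$ range over the translations, the Lorentz vector fields and the scaling field, and put
\[
\EE_\phi(t)=1+\sum_{|\alpha|\leq k_0}\|\dd Z^\alpha\phi(t)\|_{L^2}^2 .
\]
By \eqref{fields}, each $Z$ is a combination of $\dd_S$, $\dd_Y$ and $\Omega\dd_\tau$, with coefficients which are smooth in $\tau$ and polynomial in $(S,Y)$. On a time slice $dx\leq C\Omega^{-2m}dS\,dY$. So Proposition \ref{lens}(a) gives $\EE_P(t)\leq\eps^{-c}$ for all $t$, where $c$ depends only on $d$.

Let $T_1=\eps^{-2c-10}$. By \eqref{decay}, the Gronwall exponent in the standard energy estimate for $\phi-P$ on $[T,T_1]$ is $O(\eps^2)$. As $A$ is large, $\phi$ extends to time $T_1$ with $\|\phi-P\|_k\leq\lambda^{-1/2}$. Hence $\EE_\phi(T_1)\leq3\eps^{-c}$.

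For $t\geq T_1$ we use the vector field method \cite{hormander,alinhac}. Write $\EE=\EE_\phi$, $r=|x|$ and $\bar\dd_i=\dd_i+(x^i/r)\dd_t$. Then
\[
|\la df,dg\ra|\leq C\big(|\bar\dd f||\dd g|+|\dd f||\bar\dd g|\big),\qquad |\bar\dd f|\leq Ct^{-1}\sum|Zf| .
\]
For $|\alpha|\leq k_0/2+1$, the Klainerman--Sobolev inequality and an integration from $r=t+R$ give
\[
|\dd Z^\alpha\phi|\leq C\EE^{1/2}t^{-1/2}\la t-r\ra^{-1/2},\qquad |\bar\dd Z^\alpha\phi|\leq C(R\EE)^{1/2}t^{-3/2}\la t-r\ra^{1/2}.
\]
Commute \eqref{cubic} with $Z^\alpha$ for $|\alpha|\leq k_0$, and multiply by $\exp(-\arctan(t-r))\,\dd_tZ^\alpha\phi$. The weight produces a positive term comparable to $\la t-r\ra^{-2}|\bar\dd Z^\alpha\phi|^2$. Each error term is quartic, has two factors of low order, and contains a null form $\la df,dg\ra$.

If $\bar\dd$ falls on a factor of low order, the term contributes at most $CRt^{-2}\EE^2$. Otherwise it is bounded pointwise by $C\EE t^{-1}\la t-r\ra^{-1}|\bar\dd Z^{\alpha'}\phi||\dd Z^{\alpha''}\phi|$. By Cauchy--Schwarz and the positive term, it then contributes at most $Ct^{-2}\EE^3$. So an energy $\tilde\EE$ comparable to $\EE$ satisfies $\tilde\EE'\leq CRt^{-2}\tilde\EE^3$. Since $R\eps^{-2c}/T_1=\eps^5$, we get $\EE\leq C\eps^{-c}$ for all $t\geq T_1$. In particular $|\dd\phi|\leq\eps$ there.
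\end{proof}

\subsection{The iteration}

\begin{proof}[Proof of Theorem \ref{main}]
For each $k$, let $\eps_*(k)$ be a threshold below which the preceding results hold, for both values of $k'$. Choose $k_1\geq\max(k_0,n+d)$ and $\eps_1<\eps_*(k_1)$. Define $\eps_{i+1}=\eps_i^{B(k_i)}$. Put $k_{i+1}=k_i+1$ if $\eps_{i+1}<\eps_*(k_i+1)$, and $k_{i+1}=k_i$ otherwise. Then $\eps_i<\eps_*(k_i)$ for all $i$, and $k_i\to\infty$.

We use the index $i$ for the objects of level $(k_i,\eps_i)$, and take level $i+1$ as its primed level. The coordinates $X_i$ are related by $X_{i+1}=\Lambda_iX_i$, and $X_1=X$. Let $\KK_1=\RR^{1+d}$, and let $\KK_{i+1}$ be the set $\KK'$ of level $i$. These sets are nested neighbourhoods of the origin, and they shrink to it.

\emph{Choice of data.} Proposition \ref{step} and Lemma \ref{handover} define maps $\FF_{i+1}\to\FF_i$. Each $\FF_i$ is nonempty and compact in the weak topology. The maps are continuous, since by the uniform bounds and uniqueness, weak convergence of the data implies $C^2$ convergence of the solutions. An inverse limit of nonempty compact Hausdorff spaces is nonempty. So there is a sequence $\mathbf f_i\in\FF_i$ in which each term is the image of the next.

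For $j>i$, the data $\mathbf f_j$ lie in $H^{k_j+1}\times H^{k_j}$. By persistence of regularity and Lemma \ref{handover}, so does $\mathbf f_i$. Since $k_j\to\infty$, every $\mathbf f_i$ is smooth.

\emph{Gluing.} In the coordinates of level $i$, let $\phi_i$ be $\hat P_i$ for $|t|<t_1$. For $t\geq t_1$ let it be the solution from Proposition \ref{step} with data $\mathbf f_i$, and for $t\leq-t_1$ put $\phi_i(X)=\phi_i(-X)$. For $i=1$, extend to all times by Lemma \ref{global}. Each $\phi_i$ is a smooth solution outside $\KK_{i+1}$. Define $\phi$ on $\KK_i\setminus\KK_{i+1}$ by transforming $\phi_i$ to the coordinates of level $1$, and put $\phi(0)=0$.

Near the lateral boundary of $\KK_{i+1}$, both $\phi_i$ and $\phi_{i+1}$ vanish. On its top and bottom faces their Cauchy data agree, by the choice of $\mathbf f_i$ and because $\hat P_i$ vanishes there. So $\phi$ is a smooth solution on $\RR^{1+d}\setminus\{0\}$, supported in $\{|x|\leq|t|+R_1\}$. This proves (i).

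\emph{Slope.} Up to a reflection, the map $X\mapsto X_i$ is a dilation by $\lambda_1\cdots\lambda_{i-1}$ composed with a boost which multiplies the null coordinates by $b_i^{\pm1}$. Here $b_1=1$ and $b_{i+1}=\beta_i/b_i$. By induction $1\leq b_{i+1}\leq\beta_i\leq\eps_{i+1}^{-1/10}$. Proposition \ref{step}(a) therefore gives
\[
|\phi|+|\dd\phi|\leq C\eps_i^{2/5}\qquad\text{on }\KK_i\setminus\KK_{i+1},\ i\geq2,
\]
and $|\dd\phi|\leq\eps_1^{1/2}$ outside $\KK_2$. Thus $\phi\in C^1$ and $\dd\phi(0)=0$. Let $T$ be the time $\eps_1^{-7}$ of level $1$. By \eqref{decay} and Proposition \ref{step}(b), the derivatives of $\phi$ of order at most $n$ are $O(\eps_1)$ at $t=\pm T$. Taking $\eps_1$ small proves (ii).

\emph{Curvature.} The point given by Proposition \ref{step}(c) at level $i\geq2$ lies in $\KK_i\setminus\KK_{i+1}$, inside the future light cone of the origin. In the units of level $1$, the scalar curvature there has absolute value at least $\lambda_{i-1}^2\eps_i^3$. This tends to infinity, as $A\geq2B$. Since $\phi$ is even, (iii) follows.
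\end{proof}

\begin{proof}[Proof of Corollary \ref{gas}]
In the ambient space put $\mathsf t=t+z$ and $\xi=\frac12(t-z)$, so that the metric is $-2\,d\mathsf t\,d\xi+|dx|^2$. For small $\delta_0$, the hypersurface of Theorem \ref{main} is a graph $\xi=\varphi(\mathsf t,x)$. The function $\varphi$ is $C^1$, is smooth away from the origin, and equals $\mathsf t/2$ for large $|x|$. The area element is $\rho^{-1}d\mathsf t\,dx$, where
\[
\rho=(2\varphi_{\mathsf t}+|\nabla\varphi|^2)^{-1/2}.
\]
Put $v=\nabla\varphi$. The Euler--Lagrange equation is $\rho_{\mathsf t}+\nabla\cdot(\rho v)=0$. The gradient of the identity $\varphi_{\mathsf t}+\frac12|v|^2=\frac12\rho^{-2}$ is the momentum equation with $p=-1/\rho$.

If $\nabla(\rho,v)$ were bounded for $\mathsf t<0$, these equations would bound all second derivatives of $\varphi$ there. The inside of the past light cone of the origin lies in $\{\mathsf t<0\}$, so this would contradict Theorem \ref{main}(iii).
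\end{proof}

\end{document}
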